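\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\holim}{\operatorname{holim}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Factoring power maps at the prime $2$]
{Factoring power maps through iterated suspensions at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
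At an odd prime $p$, the $p^{k}$-power map on $\Omega^{2k}S^{2n+2k+1}$
factors through $S^{2n+1}$. We determine when the same holds at the prime
$2$, for $n$ large compared with $k$ and with any number of extra loops
allowed. It holds only in the case found by Selick, when $k=1$ and $n$ is
odd. In particular the $16^{th}$-power map does not factor through the
eightfold suspension, and no induction by factorizations of bounded length can
reach the growth rate predicted by the Barratt--Mahowald conjecture.
The obstructions lie in Morava $E$-theories of unbounded height.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Write $E^{2k}\colon S^{2n+1}\lra\Omega^{2k}S^{2n+2k+1}$ for the iterated
suspension. At an odd prime $p$, Cohen, Moore and Neisendorfer~\cite{CMN,N}
factored the $p^{th}$-power map through $E^{2}$. Hence the $p^{k}$-power map
factors through $E^{2k}$, and their exponent theorem for spheres follows.
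This paper is about the same question at $2$, where all spaces and spectra
will be localized.

For $n,k\geq 1$ let $\nu(n,k)$ be the least integer $r\geq 0$ such that, for some
$j\geq 0$, the $2^{r}$-power map on $\Omega^{j+2k}S^{2n+2k+1}$ is homotopic
to a composite
\[\Omega^{j+2k}S^{2n+2k+1}\lra\Omega^{j}S^{2n+1}
  \xrightarrow{\ \Omega^{j}E^{2k}\ }\Omega^{j+2k}S^{2n+2k+1}.\]
Composing factorizations gives $\nu(n,k+l)\leq\nu(n,k)+\nu(n+k,l)$.
The inequality $\nu(n,1)\leq 2$ goes back to James~\cite{J}. Theriault showed that
it holds with $j=0$, in the course of constructing $2$-primary Anick
fibrations~\cite[Theorem 1.4]{Th}. Selick~\cite{S} proved that
$\nu(n,1)\leq 1$ when $n$ is odd, and Richter~\cite{Ri} removed the extra loops.
Together these give Selick's bound, of about $2^{3n/2}$, for the exponent of the
$2$-torsion in $\pi_{*}(S^{2n+1})$.

The Barratt--Mahowald conjecture predicts that $2^{n}$ suffices if
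$n\equiv 0,3\pmod 4$, and $2^{n+1}$ otherwise. These numbers
are the stable orders of the projective spaces $\mathbb{R}P^{2n}$, as
computed by Toda~\cite{To}. His result suggests a way to prove the
conjecture. In the metastable range the fiber of $E^{2k}$ is a suspension
of $\mathbb{R}P^{2n+2k}_{2n+1}$. If $n$ is divisible by a large power of $2$ and
$k\equiv 0,3\pmod 4$, this complex has stable order $2^{k}$. So although one
double suspension may cost a factor of $4$, one could hope that four of them
together cost only $16$, or at least that $\nu(n,k)=k$ for some larger $k$.
Our main result is that this fails for every $k$.

\begin{theorem}
\label{main}
For each $k\geq 1$ there is an integer $n_{0}$ such that the following
holds for all $n\geq n_{0}$. If $k=1$ and $n$ is odd then $\nu(n,k)=1$. In every
other case
\[\nu(n,k)\geq k+1.\]
\end{theorem}

For large $n$, then, Selick's factorization is the only instance of the
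Cohen--Moore--Neisendorfer factorization at $2$. We get $\nu(n,2)=3$,
$\nu(n,3)=4$ for odd $n$, and $5\leq\nu(n,4)\leq 6$. The metastable range
already gives obstructions for some $k$, such as $k=2$, but we know of no earlier
obstruction when $k$ is divisible by $4$.

There are two consequences. The first shows that the relative form of the
Barratt--Mahowald conjecture is false for $H$-space exponents: the fiber of an
iterated suspension need not be annihilated by the stable order of the
corresponding stunted projective space.

\begin{corollary}
\label{fibercor}
Let $k\geq 2$ and $n\geq n_{0}$, and let $F$ be the homotopy fiber of
$E^{2k}\colon S^{2n+1}\lra\Omega^{2k}S^{2n+2k+1}$. Then the $2^{k}$-power
map on $\Omega^{j}F$ is essential for every $j\geq 1$.
\end{corollary}

The second shows that composing factorizations of bounded length, as
James, Selick, and Cohen, Moore and Neisendorfer did, cannot give even the
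bound $2^{n+o(n)}$ at the prime $2$.

\begin{corollary}
\label{stepcor}
For each $b\geq 1$ there is a constant $C$ such that every sequence
$1\leq n_{1}<\cdots<n_{s}$ with $n_{i+1}-n_{i}\leq b$ satisfies
\[\sum_{i=1}^{s-1}\nu(n_{i},n_{i+1}-n_{i})\geq
  \Bigl(1+\frac{1}{b+1}\Bigr)(n_{s}-n_{1})-C.\]
\end{corollary}

These results concern maps between loop spaces. They neither prove nor
disprove the Barratt--Mahowald conjecture itself, and they do not improve
Selick's bound. We give no estimate for $n_{0}$, and we do not know whether
$\nu(n,k)-k$ is bounded.

The proof rests on two preliminary results. Fix a height $h\geq 1$. Let $L_{K}$
be localization at the Morava $K$-theory $K(h)$, and let $\Phi$ be the
Bousfield--Kuhn functor followed by $L_{K}$. A factorization of a power map
need not respect Goodwillie towers. The first result lets us get at a single
layer anyway.

\begin{theorem}
\label{split}
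Let $Z$ be a finite spectrum of type $h$, with maps $\eta\colon S^{0}\lra Z$ and
$\mu\colon Z\wedge Z\lra Z$ such that $\mu\circ(\eta\wedge 1)\simeq 1$. For all
sufficiently large $n$, the Goodwillie tower of $\Phi(S^{2n+1})$ splits after
smashing with $Z$.
\end{theorem}

Up to suspension, the last layer of this tower is $L_{K}L(h)_{2n+1}$, where
$L(h)_{2n+1}$ is the Steinberg summand of a Thom spectrum over $B(\ZZ/2)^{h}$.
Let $\EE$ be Morava $E$-theory of height $h$, with $C_{2}$ acting by the formal
inverse. By a \emph{module} we mean an $\EE$-module in spectra with $C_{2}$-action.
Let $\sigma$ be the sign representation and put $\EE(i)=\Sigma^{i(1-\sigma)}\EE$.
This module depends exactly on the class of $i$ modulo $2^{h+1}$.
The second result identifies the last layer as a module.

\begin{theorem}
\label{pure}
For each $n\geq 0$ there is a unique $\epsilon_{h}(n)\in\ZZ/2^{h+1}$ such that
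\[M_{n}=L_{K}\bigl(\EE\wedge L(h)_{2n+1}\bigr)\]
is equivalent to a nonempty finite wedge of copies of $\EE(\epsilon_{h}(n))$. If $k$ is
an odd multiple of $2^{h}$, then $\epsilon_{h}(n+k)=\epsilon_{h}(n)+2^{h}$.
\end{theorem}

On the $\EE$-homology of the last layer, $E^{2k}$ is $2^{k}$ times an
isomorphism. Using Theorem~\ref{split}, we show that a factorization of the
$2^{k}$-power map forces $\epsilon_{h}(n+k)=\epsilon_{h}(n)$. Theorem~\ref{pure}
forbids this at a suitable height.

The $\EE$-homology of $\Phi(S^{2n+1})$ was studied by Behrens and
Rezk~\cite{BR}, and computed at height $2$ by Zhu~\cite{Z}. What we use
is the finer information in the $C_{2}$-action, made accessible by Hahn and
Shi~\cite{HaS}. The Thom class calculation in Lemma~\ref{thom} is a version of
the orientation theorem of Kitchloo and Wilson~\cite{KW}, and Balderrama~\cite{Ba}
has computed the Real-oriented cohomology of the spectra $L(1)_{m}$.
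Theorem~\ref{split} is deduced from a splitting of Heuts~\cite{He}, which
relies on work of Kuhn~\cite{K1}.

Section~\ref{sec:layers} describes the layers. Theorems~\ref{split}
and~\ref{pure} are proved in Sections~\ref{sec:split} and~\ref{sec:pure},
and Theorem~\ref{main} and its corollaries in Section~\ref{sec:proof}. One
algebraic statement about Steinberg modules is postponed to
Section~\ref{sec:deferred}.

\section{The layers of the Goodwillie tower}
\label{sec:layers}

We have $\EE_{*}=\EE_{0}[u^{\pm 1}]$, where $|u|=2$ and
$\EE_{0}=W(\mathbb{F}_{2^{h}})[[u_{1},\ldots,u_{h-1}]]$. Put $u_{h}=1$,
$I_{j}=(2,u_{1},\ldots,u_{j-1})$ and $\mm=I_{h}$. The functor $\Phi$ preserves
homotopy fibrations and products, and $\Phi\Omega^{\infty}\simeq L_{K}$~\cite{K2}.
In particular it turns the $2^{r}$-power map on a loop space into
multiplication by $2^{r}$.

Let $V_{j}=(\ZZ/2)^{j}$, with reduced real regular representation $\rb$. Let
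$e\in\ZZ_{(2)}[GL(V_{j})]$ be the Steinberg idempotent, and define
$L(j)_{m}=e\cdot\Sigma^{\infty}BV_{j}^{m\rb}$. Thus $L(0)_{m}=S^{0}$. Inclusions
of representations give maps $L(j)_{m}\lra L(j)_{m+1}$. Write $P_{d}$ for the
stages of the Goodwillie tower of the identity, and
$\mathbb{D}_{d}(X)=(\partial_{d}\wedge X^{\wedge d})_{h\Sigma_{d}}$ for the spectra
giving its layers. Parts (a) and (b) below are due to Arone and
Mahowald~\cite{AM} and Arone and Dwyer~\cite{AD} (see also~\cite{Be}), part (c)
to Mitchell and Priddy~\cite{MP}, and part (d) to Takayasu~\cite{Ta}.

\begin{theorem}
\label{facts}
Let $m$ be odd.
\begin{enumerate}
\item[(a)] $\mathbb{D}_{d}(S^{m})$ is contractible unless $d$ is a power of $2$, and
$\mathbb{D}_{2^{j}}(S^{m})\simeq\Sigma^{m-j}L(j)_{m}$. The double suspension induces
the map $L(j)_{m}\lra L(j)_{m+2}$.
\item[(b)] $\Phi(S^{m})\lra\Phi P_{2^{h}}(S^{m})$ is an equivalence.
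\item[(c)] $L(j)_{0}\lra L(j)_{1}$ has a right homotopy inverse.
\item[(d)] For $j\geq 1$ there is a cofibration
$\Sigma L(j-1)_{3}\lra L(j)_{1}\lra L(j)_{2}$. \qed
\end{enumerate}
\end{theorem}

Put $A_{n}=\Sigma^{-2n-1}\Phi(S^{2n+1})$, and write $E^{2k}\colon A_{n}\lra A_{n+k}$
for the map induced by suspension. Then $A_{n}$ is the top of a finite
tower, preserved by $E^{2k}$, with layers
\[X^{j}_{n}=\Sigma^{-j}L_{K}L(j)_{2n+1},\qquad 0\leq j\leq h.\]
In particular there is an inclusion $X^{h}_{n}\lra A_{n}$ of the last layer.

Let $B_{j}=\EE^{0}(BV_{j})$. For a character $\chi\colon V_{j}\lra\{\pm 1\}$ let
$x_{\chi}\in B_{j}$ be $u$ times the Euler class of $\chi\otimes\mathbb{C}$. We
write the character group additively. Let $f(x)$ be the Weierstrass polynomial
of the $2$-series; it is monic of degree $2^{h}$. Then
$B_{j}=\EE_{0}[x_{1},\ldots,x_{j}]/(f(x_{1}),\ldots,f(x_{j}))$, where the $x_{i}$
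correspond to any basis of characters. This ring is free over $\EE_{0}$ and becomes
\'etale on inverting $2$, so it is reduced. Let $U\in\EE^{0}(BV_{j}^{2\rb})$
be the Thom class of $\rb\otimes\mathbb{C}$, moved to degree zero by a power of $u$.
It is $GL(V_{j})$-invariant, and its restriction to the zero section is
$c=\prod_{\chi\neq 0}x_{\chi}$. Define
\[R_{j}=B_{j}/\operatorname{ann}(c)\cong cB_{j},\qquad
  \HH_{j}=e\bigl(B_{j}\rtimes GL(V_{j})\bigr)e.\]

\begin{lemma}
\label{homology}
For $n\geq 0$, $\EE^{*}L(j)_{2n+1}$ is finitely generated, free and concentrated in
even degrees. There are isomorphisms of $\HH_{j}$-modules
$\EE^{0}L(j)_{2n+1}\cong eR_{j}$ under which $L(j)_{2n+1}\lra L(j)_{2n+3}$ induces
multiplication by $c$, and this is injective. If $j=h$, then $eR_{h}\neq 0$, $c$ acts
on it as $2$ times an automorphism, and
\begin{equation}
\label{roots}
f(x)=\prod_{\chi}(x-x_{\chi})\quad\text{in } R_{h}[x].
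\end{equation}
\end{lemma}

\begin{proof}
Multiplication by $U^{n}$ identifies $\EE^{*}L(j)_{1}$ with $\EE^{*}L(j)_{2n+1}$ as
$\HH_{j}$-modules, and turns the stated map into multiplication by $c$.
By Theorem~\ref{facts}(c), $\EE^{*}L(j)_{1}$ is a summand of $\EE^{*}BV_{j}$, which
gives the first assertion for all $j$. Hence $\EE^{0}\Sigma L(j-1)_{3}=0$, and by
Theorem~\ref{facts}(d) the map $e(B_{j}U)\lra\EE^{0}L(j)_{1}$ is onto. So
$\EE^{0}L(j)_{1}$, which embeds in $eB_{j}$, is equal to $e(cB_{j})\cong eR_{j}$.

As $B_{j}$ is reduced, $c$ is not a zero divisor in $R_{j}$. For $\chi\neq\chi'$ the
difference $x_{\chi}-x_{\chi'}$ is a unit multiple of $x_{\chi+\chi'}$, so it is not
a zero divisor either. When $j=h$ we therefore have $2^{h}$ roots of $f$ whose
differences are not zero divisors, and~(\ref{roots}) follows. Comparing linear
terms shows that $c$ is twice a unit. The unit is invariant since $R_{h}$ is torsion
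free. Finally $R_{h}[\frac12]$ classifies bases of the $2$-torsion of the formal
group. So it is a $GL(V_{h})$-torsor over $\EE_{0}[\frac12]$, and $eR_{h}\neq 0$.
\end{proof}

It follows (see~\cite[\S 8]{HoS}) that $L_{K}(\EE\wedge L(j)_{2n+1})$ has even
homotopy, and that
\[N^{j}_{n}=\pi_{0}L_{K}(\EE\wedge L(j)_{2n+1})\cong\Hom_{\EE_{0}}(eR_{j},\EE_{0}).\]
The map $E^{2k}\colon N^{j}_{n}\lra N^{j}_{n+k}$ is the transpose of $c^{k}$. It is
injective and independent of $n$, and for $j=h$ it is $2^{k}$ times an isomorphism.

\section{Generalized Moore spectra and the proof of Theorem~\ref{split}}
\label{sec:split}

By~\cite[Propositions 4.22 and 7.10]{HoS} there is a tower
$\cdots\lra Z_{2}\lra Z_{1}$ of generalized Moore spectra of type $h$ under $S^{0}$
with the following properties. Each $Z_{s}$ has a map $\mu$ as in
Theorem~\ref{split}. We have $\EE_{*}Z_{s}=\EE_{*}/J_{s}$ for ideals $J_{s}\subset\mm$
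cofinal with the powers of $\mm$, and $\EE\simeq\holim\EE\wedge Z_{s}$. The map
$\hocolim DZ_{s}\lra S^{0}$ becomes an equivalence after smashing with any
finite spectrum of type $h$.

\begin{lemma}
\label{equivariant}
Let $Z$ be as in Theorem~\ref{split}, and let $d\geq 1$. For large $s$ the map
$S^{0}\lra L_{K}Z$ factors through $S^{0}\lra Z_{s}^{\wedge d}$ as a map of spectra
with $\Sigma_{d}$-action, the action on $L_{K}Z$ being trivial.
\end{lemma}

\begin{proof}
Let $C_{s}$ be the fiber of $S^{0}\lra Z_{s}^{\wedge d}$ and put
$Y_{s}=DC_{s}\wedge L_{K}Z$. The obstruction to the factorization is an element
of $\pi_{0}Y_{s}^{h\Sigma_{d}}$, and these elements correspond under the maps
$Y_{s}\lra Y_{s+1}$.

The norm $(Y_{s})_{h\Sigma_{d}}\lra Y_{s}^{h\Sigma_{d}}$ is a $K(h)$-equivalence, by the
vanishing of $K(h)$-local Tate spectra~\cite{K1}. Its target is $K(h)$-local. So is its
source, which is the smash product of $Z$ with an $E(h)$-local spectrum. The
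norm is therefore an equivalence, and
\[\operatorname{colim}\pi_{0}Y_{s}^{h\Sigma_{d}}\cong
  \pi_{0}(\hocolim Y_{s})_{h\Sigma_{d}}.\]
But $\hocolim DC_{s}$ is the cofiber of $(\hocolim DZ_{s})^{\wedge d}\lra S^{0}$, which
is an equivalence after smashing with $Z$. Thus $\hocolim Y_{s}$ is contractible, and
the obstruction vanishes for large $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{split}]
Choose $s$ so that Lemma~\ref{equivariant} holds for all $d\leq 2^{h}$. If $m=2n+1$
is large, the map $S^{m}\lra S^{m}\wedge Z_{s}$ is the stabilization of a map of
spaces $S^{m}\lra W$, where $W$ is the double suspension of a finite type $h$
complex with a $v_{h}$ self-map. Heuts showed that the Goodwillie tower of $\Phi$
splits at such a space~\cite[Theorem 2.13 and its proof]{He}. That is,
$L_{K}\mathbb{D}_{d}(W)\lra\Phi P_{d}(W)$ has a left homotopy inverse. Consider the
composite
\[\Phi P_{d}(S^{m})\lra\Phi P_{d}(W)\lra
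  L_{K}(\partial_{d}\wedge S^{md}\wedge Z_{s}^{\wedge d})_{h\Sigma_{d}}
  \lra L_{K}\mathbb{D}_{d}(S^{m})\wedge Z,\]
in which the middle map is this left inverse and the last comes from
Lemma~\ref{equivariant}. By naturality its restriction to
$L_{K}\mathbb{D}_{d}(S^{m})$ is $1\wedge\eta$. Smashing with $Z$ and applying $\mu$
gives a left inverse for
$L_{K}\mathbb{D}_{d}(S^{m})\wedge Z\lra\Phi P_{d}(S^{m})\wedge Z$.
Taking $d=2^{j}$ for $0\leq j\leq h$, we obtain an equivalence
\begin{equation}
\label{splitting}
A_{n}\wedge Z\simeq\bigvee_{j=0}^{h}X^{j}_{n}\wedge Z
\end{equation}
which respects the filtration given by the tower and is the identity on layers.
\end{proof}

\section{Homotopy fixed points and the proof of Theorem~\ref{pure}}
\label{sec:pure}

Hahn and Shi~\cite[Theorems 1.1 and 1.2]{HaS} proved that $\EE$ is Real
oriented, and that its $RO(C_{2})$-graded homotopy fixed point spectral sequence
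begins with
\[\EE_{0}[\bar{u}^{\pm 1}]\otimes\ZZ[u_{2\sigma}^{\pm 1},a_{\sigma}]/(2a_{\sigma}).\]
Here $\bar{u}$ has degree $1+\sigma$, and $u^{2}=\bar{u}^{2}u_{2\sigma}$. The classes
$\bar{u}$ and $a_{\sigma}$ and the elements of $\EE_{0}$ are permanent cycles, and the
differentials are generated by
\[d_{2^{j+1}-1}(u_{2\sigma}^{2^{j-1}})=u_{j}\bar{u}^{2^{j}-1}a_{\sigma}^{2^{j+1}-1},
  \qquad 1\leq j\leq h.\]
We take the complex orientation of $\EE$ to be the one underlying a Real orientation.

It helps to compress the grading. Let $M$ be a module with even homotopy.
Invert $a_{\sigma}$ in its homotopy fixed point spectral sequence, and use the
invertible permanent cycles $a_{\sigma}$ and $\bar{u}$ to move every class to
filtration zero and a degree of the form $i(1-\sigma)$. The result is a spectral
sequence $T_{q}(M)$, $q\geq 2$, graded by $i\in\ZZ$. Its differential $\delta_{q}$ is
$d_{2q-1}$ and has degree $-q$, and in degree $i$ the group $T_{2}(M)$ is
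$\hat{H}^{0}(C_{2};\pi_{0}M\otimes\mathrm{sgn}^{\otimes i})$. Pairings of modules give
pairings of spectral sequences satisfying the Leibniz rule.

Write $w^{2}=u_{2\sigma}$, so that $w^{i}$ has degree $i$. If $\pi_{0}M$ is torsion
free with trivial action then $T_{2}(M)=(\pi_{0}M/2)[w^{\pm 2}]$. For $1\leq j\leq h$
the theorem of Hahn and Shi says that
\begin{equation}
\label{TE}
T_{q}(\EE)=(\EE_{0}/I_{j})[w^{\pm 2^{j}}]\ \text{ for }2^{j-1}<q\leq 2^{j},
\qquad\delta_{2^{j}}(w^{2^{j}})=u_{j},
\end{equation}
and that $T_{q}(\EE)=0$ for $q>2^{h}$. Hence $T_{q}(M)=0$ for $q>2^{h}$ and all $M$.

By induction on $r$, the localization map on the $r^{th}$ page is onto in
filtration $\geq 0$ and bijective in filtration $\geq r-1$. This has two consequences.
The homotopy fixed point spectral sequence of $M$ has a horizontal vanishing line
at a finite page, so it converges strongly. And a class in filtration zero is a
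permanent cycle if and only if its image in $T_{2}(M)$ is a cycle for every
$\delta_{q}$. For example, $w^{2^{h+1}}$ gives an equivalence $\EE(2^{h+1})\simeq\EE$.

From now on write $V$, $B$, $R$ and $\HH$ for $V_{h}$, $B_{h}$, $R_{h}$ and $\HH_{h}$. Let
$\LL_{m}=\Map(BV^{2m\rb},\EE)$, so that $\pi_{0}\LL_{m}=B\cdot U^{m}$. Conjugation
makes $\chi\otimes\mathbb{C}$ a Real line bundle over $BV$, and $x_{\chi}$ lifts to
$\bar{u}$ times its Real Euler class. So every element of $B$ lifts to
$\pi_{0}\LL_{0}^{hC_{2}}$. It follows that $C_{2}$ acts trivially on $B$, that
$T_{q}(\LL_{0})=B\otimes_{\EE_{0}}T_{q}(\EE)$, and that each element of $\HH$ acts on
$\pi_{0}M_{n}$ through a map of modules $M_{n}\lra M_{n}$. Also $C_{2}$ acts trivially
on $\pi_{0}M_{n}=N^{h}_{n}$. This is clear for $n=0$, and the general case follows
since $N^{h}_{0}\lra N^{h}_{n}$ is a rational isomorphism of torsion free groups.

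We need one algebraic fact, proved in Section~\ref{sec:deferred}.

\begin{proposition}
\label{indecomposable}
Let $\kappa$ be an algebraically closed field of characteristic $2$ which is an
$\EE_{0}$-algebra. Then $eR\otimes_{\EE_{0}}\kappa$ is an indecomposable module over
$\HH\otimes_{\EE_{0}}\kappa$.
\end{proposition}

\begin{lemma}
\label{weight}
The module $M_{n}$ is a nonempty finite wedge of copies of $\EE(\epsilon)$, for an
integer $\epsilon$ which is unique modulo $2^{h+1}$.
\end{lemma}

\begin{proof}
Put $N=\pi_{0}M_{n}$. Suppose that $1\leq j\leq h$ and that, for some even $\epsilon$,
the classes $yw^{\epsilon}$ with $y\in N$ survive to the page $q=2^{j-1}+1$ and give
\[T_{q}(M_{n})=(N/I_{j})\,w^{\epsilon}[w^{\pm 2^{j}}].\]
This holds for $j=1$ with $\epsilon=0$. For degree reasons the next possible
differential is $\delta=\delta_{2^{j}}$. Define an endomorphism $\theta$ of $N/I_{j}$ by
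$\delta(yw^{\epsilon})=\theta(y)w^{\epsilon-2^{j}}$. It commutes with the action of $\HH$.
By~(\ref{TE}) and the Leibniz rule,
\[\delta(yw^{\epsilon-2^{j}})=(\theta(y)+u_{j}y)\,w^{\epsilon-2^{j+1}}.\]
So $\delta^{2}=0$ gives $\theta^{2}=u_{j}\theta$. Let $\kappa$ be an algebraic closure of
the fraction field of $\EE_{0}/I_{j}$. Then $\theta/u_{j}$ is an $\HH$-linear idempotent on
$N\otimes\kappa$, which is dual to $eR\otimes\kappa$. By
Proposition~\ref{indecomposable} this idempotent is $0$ or $1$. As $N/I_{j}$ is free
over the domain $\EE_{0}/I_{j}$, either $\theta=0$ or $\theta=u_{j}$. In the second case
replace $\epsilon$ by $\epsilon-2^{j}$; this does not affect the hypothesis, and makes
$\theta=0$.

Now $\delta$ kills $yw^{\epsilon}$ and sends $yw^{\epsilon+2^{j}}$ to $u_{j}yw^{\epsilon}$.
Multiplication by $u_{j}$ is injective on $N/I_{j}$, so if $j<h$ the hypothesis holds
for $j+1$.

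After the step $j=h$, every $yw^{\epsilon}$ is a cycle for all the differentials.
So each $y\in N$ is realized by a map of modules $\EE(\epsilon)\lra M_{n}$, and a basis
of $N$ gives the required equivalence. The wedge is nonempty by Lemma~\ref{homology}.
Finally, the class of $\epsilon$ modulo $2^{h+1}$ consists of the degrees in which
$T_{2^{h}}(M_{n})$ is nonzero and $\delta_{2^{h}}$ vanishes.
\end{proof}

\begin{lemma}
\label{thom}
If $k$ is an odd multiple of $2^{h}$, then $U^{k}$ survives to $T_{2^{h}}(\LL_{k})$ and
$\delta_{2^{h}}(U^{k})=U^{k}w^{-2^{h}}$.
\end{lemma}

\begin{proof}
The generator of $C_{2}$ multiplies $U$ by a unit of $B$ whose square is $1$. So
$U^{m}$ is invariant for even $m$ and defines a class in $T_{2}(\LL_{m})$. If this class
survives to $T_{q}$, then multiplication by it is an isomorphism
$T_{q}(\LL_{0})\lra T_{q}(\LL_{m})$, since it is one on $T_{2}$.

Suppose that $U^{m}$ survives to $T_{2^{j}}$, where $1\leq j<h$. Using the pairing
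$\LL_{m}\wedge\LL_{m}\lra\LL_{2m}$ we get
$\delta_{2^{j}}(U^{2m})=2U^{m}\delta_{2^{j}}(U^{m})=0$. Then $T_{2^{j}+1}(\LL_{2m})$ is
concentrated in degrees divisible by $2^{j+1}$, so $U^{2m}$ survives to $T_{2^{j+1}}$.
Starting from $m=k/2^{h-1}$, we conclude that $U^{k}$ survives to $T_{2^{h}}$.

Write $\delta_{2^{h}}(U^{k})=\theta U^{k}w^{-2^{h}}$ with $\theta\in B/\mm B$. As before
$\theta^{2}=\theta$. The ring $B/\mm B$ is local, so $\theta$ is $0$ or $1$. Restrict to
the bottom cell of the Thom space. This sends $U^{k}$ to
$u^{l}=\bar{u}^{l}w^{l}$, where $l=k(2^{h}-1)$ is an odd multiple of $2^{h}$. By~(\ref{TE})
this class supports a nonzero $\delta_{2^{h}}$. Hence $\theta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pure}]
Lemma~\ref{weight} defines $\epsilon_{h}(n)$. Let $k$ be an odd multiple of $2^{h}$.
The Thom diagonal, composed with the inclusion and projection of Steinberg summands,
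gives a cap product pairing $\LL_{k}\wedge M_{n+k}\lra M_{n}$. Since $U$ is
$GL(V)$-invariant, capping with $U^{k}$ is an isomorphism on $\pi_{0}$. By
Lemma~\ref{thom} it commutes with $\delta_{q}$ for $q<2^{h}$, so it is an isomorphism
$T_{2^{h}}(M_{n+k})\lra T_{2^{h}}(M_{n})$. Let $y$ be a nonzero class of degree
$\epsilon_{h}(n+k)$ in the source. Then $\delta_{2^{h}}(y)=0$, and so
\[\delta_{2^{h}}(U^{k}\cap y)=(U^{k}\cap y)w^{-2^{h}}\neq 0.\]
The target of this differential is a nonzero cycle, so its degree
$\epsilon_{h}(n+k)-2^{h}$ is congruent to $\epsilon_{h}(n)$.
\end{proof}

\section{The obstruction to a factorization}
\label{sec:proof}

Call a map of modules $M\lra M'$ \emph{nonzero modulo $\mm$} if the image of
$\pi_{0}M$ is not contained in $\mm\cdot\pi_{0}M'$.

\begin{lemma}
\label{compact}
For large $s$ the following holds: if a map of modules
$\EE(i)\lra\EE\wedge Z_{s}$ is nonzero modulo $\mm$, then $i\equiv 0\pmod{2^{h+1}}$.
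\end{lemma}

\begin{proof}
By periodicity it suffices to treat one $i$ with $0<i<2^{h+1}$. The group
$\pi_{i(1-\sigma)}(\EE\wedge Z_{s})^{hC_{2}}$ of such maps is finite, because the spectral
sequence computing it has finite terms and a horizontal vanishing line. The maps
which are nonzero modulo $\mm$ form an inverse system of finite sets as $s$ varies.
If none of these sets were empty, their limit would not be empty. There would
then be a class in $\pi_{i(1-\sigma)}\EE^{hC_{2}}$ restricting to a unit $y\in\EE_{0}$.

This is impossible for odd $i$, when $C_{2}$ acts on the underlying group by $-1$.
If $i$ is an odd multiple of $2^{j}$ with $1\leq j\leq h$, it is impossible because
$\delta_{2^{j}}(yw^{i})=yu_{j}w^{i-2^{j}}\neq 0$ by~(\ref{TE}). So one of the sets is empty,
and hence so are all later ones.
\end{proof}

\begin{proposition}
\label{obstruction}
Fix $h,k\geq 1$. For all sufficiently large $n$, if $\nu(n,k)\leq k$ then
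$\epsilon_{h}(n+k)=\epsilon_{h}(n)$.
\end{proposition}

\begin{proof}
The maps $E^{2k}\colon N^{j}_{n}\lra N^{j}_{n+k}$ are injective and independent of $n$.
By the Artin--Rees lemma there is an integer $b$, depending only on $h$ and $k$, such that
\begin{equation}
\label{artinrees}
E^{2k}(y)\in\mm^{t+b}N^{j}_{n+k}\ \Longrightarrow\ y\in\mm^{t}N^{j}_{n}
\qquad(t\geq 0,\ 0\leq j\leq h).
\end{equation}
Choose $Z=Z_{s}$ so that Lemma~\ref{compact} holds and
$J=J_{s}\subset\mm^{(h+1)b+1}$. Take $n$ so large that there are
splittings~(\ref{splitting}) for $A_{n}$ and $A_{n+k}$.

Write $H(X)=\pi_{*}(\EE\wedge X\wedge Z)$. The splitting gives
\[H(A_{n})=\bigoplus_{j=0}^{h}\Sigma^{-j}(N^{j}_{n}/J)[u^{\pm 1}],\]
and similarly for $A_{n+k}$. The map $E^{2k}\colon H(A_{n})\lra H(A_{n+k})$ is
$\EE_{*}$-linear and preserves the towers. So it sends the $j^{th}$ summand into the
summands with index at least $j$, and its diagonal entries are the reductions of the
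maps in~(\ref{artinrees}). Suppose that $y=(y_{0},\ldots,y_{h})$ lies in its kernel.
Then $E^{2k}(y_{j})$ is, modulo $J$, a sum of images of $y_{0},\ldots,y_{j-1}$ under
$\EE_{*}$-linear maps. By~(\ref{artinrees}) and induction on $j$, the component $y_{j}$
lies in $\mm^{(h-j)b+1}$ times its summand. Thus
\begin{equation}
\label{kernel}
\ker\bigl(E^{2k}\colon H(A_{n})\lra H(A_{n+k})\bigr)\subset\mm H(A_{n}).
\end{equation}

Now assume that $\nu(n,k)\leq k$. Then the $2^{k}$-power map factors through
$E^{2k}$ after looping. Applying $\Phi$ gives a map $z\colon A_{n+k}\lra A_{n}$ with
$E^{2k}\circ z\simeq 2^{k}$. Let $g$ be the composite
\[X^{h}_{n+k}\lra A_{n+k}\xrightarrow{\ z\ }A_{n}\xrightarrow{1\wedge\eta}
  A_{n}\wedge Z\lra X^{h}_{n}\wedge Z,\]
where the last map is the projection in~(\ref{splitting}). Smashing with $\EE$,
localizing and suspending $h$ times gives a map of modules
$\bar{g}\colon M_{n+k}\lra M_{n}\wedge Z$.

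We claim that $\bar{g}$ is nonzero modulo $\mm$. Choose $x'\in N^{h}_{n}$ outside
$\mm N^{h}_{n}$. On the last layer $E^{2k}$ is $2^{k}$ times an isomorphism, so
$E^{2k}(x')=2^{k}x$ for some $x\in N^{h}_{n+k}$. Regard $x'$ and $x$ as elements of
$H(A_{n})$ and $H(A_{n+k})$. Then
\[E^{2k}\bigl(z_{*}(x)-x'\bigr)=2^{k}x-2^{k}x=0.\]
By~(\ref{kernel}), $z_{*}(x)\equiv x'$ modulo $\mm$. Taking last components gives
$\bar{g}_{*}(x)\equiv x'$, which proves the claim.

By Theorem~\ref{pure}, $\bar{g}$ is a matrix of maps
$\EE(\epsilon_{h}(n+k))\lra\EE(\epsilon_{h}(n))\wedge Z$. Some entry is nonzero modulo
$\mm$, and Lemma~\ref{compact} gives $\epsilon_{h}(n+k)=\epsilon_{h}(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $n^{+}$ for the least even integer which is at least $n$. Selick's theorem
says that $\nu(n,1)\leq 1$ for odd $n$. So Proposition~\ref{obstruction} shows that, for
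each fixed $h$, we have $\epsilon_{h}(n)=\epsilon_{h}(n^{+})$ for all large $n$.

Fix $k$ and the parity of $n$, excluding the case where $k=1$ and $n$ is odd. The
integer $l=(n+k)^{+}-n^{+}$ is $k$ if $k$ is even, $k+1$ if $k$ is odd and $n$ is even,
and $k-1$ if both are odd. So $l$ is even and positive. Let $h\geq 1$ be such
that $l$ is an odd multiple of $2^{h}$. If $n$ is large and $\nu(n,k)\leq k$, then
Proposition~\ref{obstruction} gives
\[\epsilon_{h}(n^{+}+l)=\epsilon_{h}(n+k)=\epsilon_{h}(n)=\epsilon_{h}(n^{+}).\]
This contradicts Theorem~\ref{pure}. Hence $\nu(n,k)\geq k+1$.

In the excluded case, for large $n$ we have
$3\leq\nu(n-1,2)\leq\nu(n-1,1)+\nu(n,1)\leq 2+\nu(n,1)$. So $\nu(n,1)=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fibercor}]
The connecting map $\Omega^{j+2k+1}S^{2n+2k+1}\lra\Omega^{j}F$ is a loop map, so it
commutes with power maps. If $2^{k}$ were null homotopic on $\Omega^{j}F$, then the
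$2^{k}$-power map on its source would lift through $\Omega^{j+1}E^{2k}$. This would give
$\nu(n,k)\leq k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stepcor}]
At the cost of changing $C$, assume that $n_{1}$ is large enough for
Theorem~\ref{main} to apply to all $k\leq b$. Call a step exceptional if it goes from
an odd number to the next integer. An exceptional step contributes its length to the
sum, and any other step contributes at least its length plus one. Two exceptional
steps are never adjacent. So if there are $t$ other steps, then
$n_{s}-n_{1}\leq bt+(t+1)$. The sum is at least $n_{s}-n_{1}+t$, and the inequality follows.
\end{proof}

\section{The deferred proof}
\label{sec:deferred}

It remains to prove Proposition~\ref{indecomposable}. We first recall some standard
facts. Let $\Gamma'$ be an $\mathbb{F}_{2}$-vector space of dimension $j$, and let
$G'=GL(\Gamma')$. Choose a full flag $0=W_{0}\subset\cdots\subset W_{j}=\Gamma'$. Let $P$ be
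its stabilizer, and for $1\leq i<j$ let $P_{i}$ be the stabilizer of the flag with $W_{i}$
omitted. The Steinberg module $\St'$ over $\kappa$ is simple and projective. It is
the cokernel of $\bigoplus_{i}\Ind_{P_{i}}^{G'}\kappa\lra\Ind_{P}^{G'}\kappa$, and its
$P$-invariants are one-dimensional. Take the Steinberg idempotent $e'$ to satisfy
$\kappa G'e'\cong\St'$ and $Pe'=e'$. Then for any $\kappa G'$-module $M$,
\begin{equation}
\label{steinberg}
\Hom_{G'}(\St',M)\cong e'M=\{y\in M^{P}:\tr_{P}^{P_{i}}(y)=0\text{ for }1\leq i<j\}.
\end{equation}

The next lemma is closely related to the basis for the Steinberg summand of a
polynomial algebra used by Hai, Schwartz and Nam~\cite{HSN}. We give a direct proof.

\begin{lemma}
\label{cyclic}
Let $S=\operatorname{Sym}(\Gamma'\otimes\kappa)$. Then $e'S$ is a cyclic module over
$e'(S\rtimes G')e'$.
\end{lemma}

\begin{proof}
Let $\omega_{i}$ be the product of the nonzero elements of $W_{i}$, and let
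$\omega=\omega_{1}\cdots\omega_{j-1}$. Each $\omega_{l}$ is fixed by $P$, and by $P_{i}$ for
$i\neq l$. The polynomial $F(t)=\prod_{\psi\in W_{i-1}}(t+\psi)$ is additive. The three
subspaces strictly between $W_{i-1}$ and $W_{i+1}$ are spanned over $W_{i-1}$ by vectors
$\chi_{1},\chi_{2},\chi_{3}$ with sum zero. Therefore
\[\tr_{P}^{P_{i}}(\omega_{i})=\omega_{i-1}\bigl(F(\chi_{1})+F(\chi_{2})+F(\chi_{3})\bigr)=0,\]
and $\omega\in e'S$ by~(\ref{steinberg}).

Next suppose that $y\in S^{P}$ and $\tr_{P}^{P_{i}}(y)=0$. Let
$\chi\in W_{i}\setminus W_{i-1}$, and choose a linear functional $\lambda$ on $\Gamma'$ which
vanishes on $W_{i}$ but not on $W_{i+1}$. The transvection $\tau(\psi)=\psi+\lambda(\psi)\chi$
lies in $P$. It interchanges the two intermediate subspaces other than $W_{i}$, so
$y+gy+\tau gy=0$ for some $g\in P_{i}$. Since $\tau$ acts trivially on $S/(\chi)$, it
follows that $\chi$ divides $y$.

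If $y\in e'S$ this applies for every $i<j$, so $\omega_{j-1}$ divides $y$. The quotient is
$P$-invariant and satisfies the trace conditions for $i<j-1$, so it is divisible by
$\omega_{j-2}$. Continuing, we find that $y=a\omega$ for some $a\in S$. Then
$y=e'y=(e'ae')\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{indecomposable}]
Let $\Gamma$ be the character group of $V$, and identify $GL(V)$ with $G=GL(\Gamma)$. Put
$R_{\kappa}=R\otimes_{\EE_{0}}\kappa$ and $\Lambda=R_{\kappa}\rtimes G$. We must show that
$eR_{\kappa}$ is indecomposable over $e\Lambda e$.

Let $\Pi$ be the set of roots of $f$ in $\kappa$. It is the group of $\kappa$-points of the
finite group scheme $\operatorname{Spec}\EE_{0}[x]/(f)$. The finite $\kappa$-algebra
$R_{\kappa}$ is a product of local rings $R_{\pi}$, indexed by homomorphisms
$\pi\colon\Gamma\lra\Pi$, where $\pi(\chi)$ is the residue of $x_{\chi}$. By~(\ref{roots})
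only surjective $\pi$ occur, and $G$ permutes these transitively. Fix one, with
idempotent $1_{\pi}$ and kernel $\Gamma'$, and choose a complement $\Gamma''$ to $\Gamma'$. The
stabilizer of $\pi$ is
\[G_{\pi}=\Hom(\Gamma'',\Gamma')\rtimes G',\]
where $G'=GL(\Gamma')$ acts trivially on $\Gamma''$.

The restriction of the Steinberg module $\St$ of $G$ to a parabolic subgroup is induced
from the Steinberg module of a Levi factor~\cite{Re}. Restricting further, $\St|_{G_{\pi}}$ is a
sum of $d\geq 1$ copies of $\Ind_{G'}^{G_{\pi}}\St'$. Any $\Lambda$-module $M$ is induced, as a
$G$-module, from the $G_{\pi}$-module $1_{\pi}M$. So if $\tilde{e}$ is the idempotent
$1_{\pi}e'\in\Lambda$, there are natural isomorphisms
\[eM\cong\Hom_{G}(\St,M)\cong\Hom_{G_{\pi}}(\St,1_{\pi}M)\cong(\tilde{e}M)^{\oplus d}.\]
Hence $\Lambda e\cong(\Lambda\tilde{e})^{\oplus d}$. This identifies $e\Lambda e$ with the
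$d\times d$ matrices over $\tilde{e}\Lambda\tilde{e}$, and $eR_{\kappa}$ with
$(e'R_{\pi})^{\oplus d}$. It therefore suffices to show that $e'R_{\pi}$ is indecomposable
over the subalgebra $\HH'=e'(R_{\pi}\rtimes G')e'$ of $\tilde{e}\Lambda\tilde{e}$.

Let $\mathfrak{n}$ be the maximal ideal of $R_{\pi}$. The ideal
$e'(\mathfrak{n}\rtimes G')e'$ of $\HH'$ is nilpotent, with quotient
$e'\kappa G'e'=\kappa$. So $\HH'$ is local, and it is enough to prove that $e'R_{\pi}$ is
cyclic.

The ideal $\mathfrak{n}$ is generated by the $x_{\chi}$ for $\chi\in\Gamma'$, together with
the elements $x_{\chi}-\pi(\chi)$ for $\chi$ in a basis of $\Gamma''$. The former depend
additively on $\chi$ modulo $\mathfrak{n}^{2}$, and the latter are fixed by $G'$. Thus the
associated graded ring of $R_{\pi}$ for the $\mathfrak{n}$-adic filtration is a
$G'$-equivariant quotient of $S\otimes S''$, where $S$ is as in Lemma~\ref{cyclic} and
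$S''$ is a polynomial algebra with trivial action. Multiplication by $e'$ is exact. So
Lemma~\ref{cyclic} shows that the associated graded module of $e'R_{\pi}$ is generated by
the image of $\omega$ over the associated graded algebra of $\HH'$. The filtration is
finite, so $e'R_{\pi}$ is cyclic over $\HH'$.
\end{proof}

\end{document}
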